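\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eqd}{\overset{d}{=}}

\begin{document}
\title{Liouville quantum gravity is determined by its geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Liouville quantum gravity (LQG) metric is a random fractal metric which depends on a parameter $\gamma\in(0,2)$ and gives the Brownian sphere for $\gamma=\sqrt{8/3}$. We ask how much of it is retained if one knows only which triples of points give equality in the triangle inequality. We prove that only a global constant is lost. For any coupling of two LQG planes or spheres, almost surely every bijection preserving these triples is conformal or anticonformal and multiplies all distances by the same factor, and such a bijection can exist only if the two parameters agree. We also prove that the Gaussian free field, modulo an additive constant, is a measurable function of its unparametrized LQG geodesics.
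\end{abstract}
\tableofcontents

\section{Introduction}
Liouville quantum gravity (LQG) is a family of random surfaces, indexed by $\gamma\in(0,2)$, which arise as scaling limits of random planar maps. An LQG surface is described by a variant $h$ of the Gaussian free field (GFF), and carries a metric $D_h$ constructed in \cite{DDDF,GM-uniq}. For $\gamma=\sqrt{8/3}$ the LQG sphere is, up to a constant factor, the Brownian sphere of Le Gall and Miermont \cite{LG,Mie}; see \cite{MS,GM-uniq}.

A classical problem, going back to Beltrami and Dini, asks when a metric is determined by its geodesics, viewed as sets. The Euclidean plane and the round sphere are not determined in this way, since affine and projective maps preserve their geodesics. Closed hyperbolic manifolds are \cite{Mat}. In this paper we solve the problem for LQG.

By a \emph{$\gamma$-LQG surface} we will mean a pair $(S,h)$ of one of the following two kinds. Either $S=\C$ and $h$ is a whole-plane GFF, or $S=\widehat\C$ and $h$ is the field of a unit area $\gamma$-quantum sphere with three marked points, placed at $0,1,\infty$. In a metric space $(S,D)$ we say that $y$ is \emph{between} $x$ and $z$ if
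\[
D(x,y)+D(y,z)=D(x,z).
\]
A \emph{collineation} is a bijection $\phi$ between two metric spaces such that $y$ is between $x$ and $z$ if and only if $\phi(y)$ is between $\phi(x)$ and $\phi(z)$. It is not assumed to be continuous or measurable.

\begin{theorem}\label{thm:main}
Let $\gamma,\gamma'\in(0,2)$. Consider an arbitrary coupling of a $\gamma$-LQG surface $(S,h)$ and a $\gamma'$-LQG surface $(S',h')$. Almost surely, the following holds for every collineation $\phi:(S,D_h)\to(S',D_{h'})$. We have $\gamma=\gamma'$ and $S=S'$, the map $\phi$ is conformal or anticonformal, and there is a $c>0$ such that
\[
D_{h'}(\phi(x),\phi(y))=c\,D_h(x,y)\qquad\text{for all }x,y\in S.
\]
\end{theorem}

The case $\gamma=\gamma'=\sqrt{8/3}$ gives a statement in which no embedding appears.

\begin{corollary}
For any coupling of two Brownian spheres, almost surely every collineation between them multiplies all distances by a constant.
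\end{corollary}

We deduce Theorem \ref{thm:main} from two results about the whole-plane GFF. The first says that the geodesics determine the conformal structure, even locally. Throughout the paper a \emph{geodesic} is the range of a shortest path between two distinct points. A homeomorphism $\phi:U\to U'$ between domains \emph{preserves geodesics} if an arc in $U$ is a $D_h$-geodesic exactly when its image is a $D_{h'}$-geodesic.

\begin{theorem}\label{thm:conf}
Let $h$ and $h'$ be arbitrarily coupled whole-plane GFFs, equipped with the $\gamma$-LQG and the $\gamma'$-LQG metric, respectively. Almost surely, every homeomorphism between two domains of $\C$ which preserves geodesics is conformal or anticonformal.
\end{theorem}

The second says that the geodesics, drawn in conformal coordinates, determine the field. It is an LQG version of Weyl's theorem that the conformal and projective structures together fix a Riemannian metric up to scale \cite{Weyl}. Let $\Gamma_{z,w}$ be the geodesic from $z$ to $w$, which is a.s.\ unique for fixed $z\neq w$.

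\begin{theorem}\label{thm:meas}
Let $\gamma\in(0,2)$ and let $h$ be a whole-plane GFF. Then $h$, modulo an additive constant, is a.s.\ equal to a measurable function of the sets $\Gamma_{z,w}$ for $z,w\in\Q^2$.
\end{theorem}

As far as we know, all three theorems are new for every $\gamma$. Earlier reconstruction results for LQG start from numerical data. The area measure determines the field \cite{BSS}, the metric measure space determines the conformal structure \cite{MS,AFS}, and the metric determines the measure \cite{GS}. The closest results about geodesics concern a different random geometry, the directed landscape. Dauvergne \cite{Dau} recovered it from the shapes of all its geodesics, and Rahman and Vir\'ag \cite{RV} from the shapes of the semi-infinite ones. In both works the geodesics are given in space-time coordinates. Theorem \ref{thm:meas} is the LQG counterpart of Dauvergne's theorem, while in Theorem \ref{thm:main} neither the coordinates nor the topology are given.

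The proof of Theorem \ref{thm:conf} is built on the argument by which Holden and Sun \cite{HS} showed that a space-filling SLE is determined by its Euclidean contour functions. They consider the homeomorphism $\phi$ between two embeddings of the same data, and bound $|\phi(z)-\phi(w)|$ by the triangle inequality along a chain of cells, using one embedding to control the number of cells and the other to control their sizes. Translation and scale invariance then force $\phi$ to be linear, and an ergodic average over dyadic scales shows that the linear map preserves angles. We use chains of geodesics in place of cells. Since our coupling is arbitrary, $\phi$ has no stationarity, and the image of a given geodesic may be atypical. We get around this by bounding the number of \emph{disjoint} geodesics of each size, which does not depend on the coupling. This shows that $\phi$ is a Sobolev map, hence linear to first order at almost every point, and there the ergodic argument applies. Weak-type bounds on discrete gradients of this kind are familiar in analysis on metric spaces, see e.g.\ \cite{BS}.

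Theorem \ref{thm:meas} needs a separate idea. Adding a constant to $h$ does not change the geodesics, so a geodesic of size $\eps$ feels a smooth perturbation of $h$ only through a bias of order $\eps$. We show that the sum of these biases over the plane converges weakly in $L^2$ to a derivative of $h$. The bias cannot vanish for all observables, because the law of a geodesic would then be M\"obius invariant. Averaged local statistics were used to recover the gradient of a field from its imaginary chaos in \cite{AJ}.

\begin{remark}
Both proofs use that $2/\gamma+\gamma/2>2$, so they do not cover $\gamma=2$. We also do not know whether the tree of geodesics towards a single point determines the metric.
\end{remark}

Section \ref{sec:prelim} recalls the properties of the LQG metric and contains three basic lemmas. Theorem \ref{thm:meas} is proved in Section \ref{sec:field}. Theorems \ref{thm:conf} and \ref{thm:main} are proved in Section \ref{sec:rigid}, assuming two estimates whose proofs we postpone to Section \ref{sec:tech}.

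\subsection{Notation}
The relation $a\preceq b$ means that $a/b$ is bounded above uniformly in the parameters under consideration, and $a\asymp b$ means that $a\preceq b\preceq a$. The open Euclidean disk with center $z$ and radius $r$ is $B_r(z)$, and $B_r=B_r(0)$. Diameters are Euclidean, and $\cL$ is Lebesgue measure. We identify $\C$ with $\R^2$ and write $v\cdot w$ for the scalar product and $\partial_v=v\cdot\nabla$. A \emph{dyadic} number is one of the form $2^{-k}$ with $k\geq0$. Compact sets carry the Hausdorff topology. We set $\Gamma=\Gamma_{0,1}$. Primed symbols refer to $h'$ and $\gamma'$.

\section{The LQG metric and the Gaussian free field}\label{sec:prelim}
Unless stated otherwise, $h$ is a whole-plane GFF, with covariance $-\log|z-w|$ on test functions of mean zero. Its law modulo an additive constant is invariant under M\"obius maps and reflections. Its Cameron--Martin space $H$ is the closure of $C_c^\infty(\C)$, modulo constants, for $(f,g)_\nabla=(2\pi)^{-1}\int\nabla f\cdot\nabla g$. For $f\in H$, the law of $h+f$ has density
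\[
\mathcal E(f)=\exp\big((h,f)_\nabla-\|f\|_\nabla^2/2\big)
\]
with respect to that of $h$, both taken modulo constants. We let $h_r(0)$ be the average of $h$ over $\partial B_r$, and $\cF_U$ the $\sigma$-algebra generated by $h|_U$ modulo an additive constant.

\subsection{The LQG metric}
Let $d_\gamma$ be the dimension of $\gamma$-LQG, and set $\xi=\gamma/d_\gamma$ and $Q=2/\gamma+\gamma/2>2$. The internal metric $D_h(\cdot,\cdot\,;U)$ is the infimum of lengths of paths in $U$. We use the following known facts.
\begin{itemize}
\item[(M1)] Almost surely $D_h$ is a length metric which induces the Euclidean topology, and its closed bounded sets are compact \cite{GM-uniq,DFGPS}. Two fixed points are a.s.\ joined by a unique geodesic \cite{MQ-sle}.
\item[(M2)] For a deterministic open set $U$, the metric $D_h(\cdot,\cdot\,;U)$ is a measurable function of $h|_U$. Almost surely, for every continuous $f$, the length element of $D_{h+f}$ is $e^{\xi f}$ times that of $D_h$ \cite{GM-uniq}.
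\item[(M3)] Let $k:U\to k(U)$ be a deterministic conformal or anticonformal map, and set $k\bullet h=h\circ k^{-1}+Q\log|(k^{-1})'|$, where $|\cdot|$ is the norm of the differential. Almost surely $k$ is an isometry from $D_h(\cdot,\cdot\,;U)$ to $D_{k\bullet h}(\cdot,\cdot\,;k(U))$. See \cite{GM-cov}; the case of a reflection follows from the uniqueness theorem of \cite{GM-uniq}.
\item[(M4)] If $h_2(0)=0$, then $D_h(0,1;B_2)$ has finite moments of all orders less than $4d_\gamma/\gamma^2$. If $h_1(0)=0$, then $D_h(\partial B_{1/2},\partial B_1)$ has finite moments of all negative orders \cite[Propositions 3.9 and 3.1]{DFGPS}.
\item[(M5)] (Strong confluence.) Almost surely, whenever a sequence of geodesics $P_n$ converges to a geodesic $P$, each point of $P$ other than its endpoints lies on $P_n$ for all large $n$. This is due to Miller and Qian \cite{MQ-conf} for $\gamma=\sqrt{8/3}$, and to Bhatia and Kavvadias \cite{BK} for all $\gamma\in(0,2)$.
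\end{itemize}
By (M2) and (M3), the law of the family of geodesics is invariant under Euclidean similarities. By (M1) and the Arzel\`a--Ascoli theorem, for fixed $z\neq w$ it is a.s.\ true that geodesics from $z_n$ to $w_n$ converge to $\Gamma_{z,w}$ whenever $z_n\to z$ and $w_n\to w$. Fact (M5) is not needed for Theorem \ref{thm:meas}.

For $R\geq2$ and a field $g$ on $B_R$, let
\[
E_R(g)=\{D_g(0,1;B_R)<D_g(0,\partial B_R)\}.
\]
This event depends only on $g|_{B_R}$ modulo constants. When it occurs, the geodesics from $0$ to $1$ stay in $B_R$ and are those of the internal metric, whatever the field is outside $B_R$. It will be important that the exponent in the next lemma exceeds $2$.

\begin{lemma}\label{lem:exit}
There is a $\beta\in(0,1)$ such that for each $C>0$,
\[
\P[E_R(h+f)^c]\preceq R^{-2-2\beta},
\]
uniformly over $R\geq2$ and deterministic continuous $f:B_R\to[-C,C]$.
\end{lemma}
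\begin{proof}
We may assume that $R\geq4$ and $h_2(0)=0$. Set $X=D_h(0,1;B_2)$. The variable $h_R(0)$ is centered Gaussian with variance $\log(R/2)$, and it is independent of $h|_{B_2}$, hence of $X$. By (M2) and (M3),
\[
D_h(\partial B_{R/2},\partial B_R)=R^{\xi Q}e^{\xi h_R(0)}Y_R,
\]
where $Y_R$ has the law of the second variable in (M4). For fixed $\delta>0$, the probability that $Y_R<R^{-\delta}$ therefore decays faster than any power of $R$. If $Y_R\geq R^{-\delta}$ and $E_R(h+f)$ fails, then $e^{2\xi C}Xe^{-\xi h_R(0)}\geq R^{\xi Q-\delta}$. Since $2/\xi<4d_\gamma/\gamma^2$, Markov's inequality bounds the probability of this by a constant times
\[
R^{-2Q+2\delta/\xi}\,\E[X^{2/\xi}]\,\E[e^{-2h_R(0)}]\preceq R^{2-2Q+2\delta/\xi}.
\]
So any $\beta\in(0,\min\{1,Q-2\})$ will do.
\end{proof}

We now explain how local statements pass to a general LQG surface $(S,h)$. Let $Z=\emptyset$ if $S=\C$ and $Z=\{0,1,\infty\}$ if $S=\widehat\C$. Let $\operatorname{Aut}(S)$ be the Lie group of conformal and anticonformal automorphisms of $S$. By \cite{DKRV,AHS}, the law of the quantum sphere field modulo constants is absolutely continuous with respect to that of a whole-plane GFF plus a deterministic function which is smooth outside $Z$. The metric extends to a length metric on $\widehat\C$ which induces the usual topology, since the singularities have weight $\gamma<Q$ \cite{DFGPS}.

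\begin{remark}\label{rmk:transfer}
Fix $k\in\operatorname{Aut}(S)$ and a disk $B$ whose closure lies in $\C\setminus k(Z)$. By the above and the Cameron--Martin theorem, $(k\bullet h)|_B$ can be extended, using extra randomness, to a field $\widehat h$ on $\C$ whose law modulo constants is absolutely continuous with respect to that of a whole-plane GFF. Every point of $B$ has a neighborhood such that all geodesics between points of this neighborhood stay in $B$, for both fields. These geodesics are then the same for $k\bullet h$ and for $\widehat h$. In particular, by restricting to short subarcs, we see that (M5) holds on $(S,h)$ at all points outside $Z$.
\end{remark}

\subsection{Gaussian free field lemmas}
The next lemma says that local functions of the gradient of $h$ can be summed as if they had finite range of dependence.

\begin{lemma}\label{lem:bessel}
Let $r,M>0$, and let $\mu$ be a finite measure on $\C$ with $\mu(B_{2r}(w))\leq M$ for all $w$. Let $(Y_z)$ be a measurable family of centered random variables, bounded in $L^2$, such that $Y_z$ is $\cF_{B_r(z)}$-measurable. Then, with a universal implicit constant,
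\[
\Big\|\int Y_z\,\mu(dz)\Big\|_2^2\preceq M\int\|Y_z\|_2^2\,\mu(dz).
\]
\end{lemma}
\begin{proof}
The $\sigma$-algebra $\cF_{B_r(z)}$ is generated by the variables $(h,f)_\nabla$ with $f$ orthogonal to all elements of $H$ which are constant on $B_r(z)$. Let $\Pi_z$ be the orthogonal projection onto the space of such $f$. Let $\chi$ be a smooth function supported in $B_{2r}(z)$, equal to $1$ on $B_r(z)$, with $|\nabla\chi|\preceq1/r$. If $f\in H$ has average $\bar f$ over $B_{2r}(z)$, then $f-\chi(f-\bar f)$ is constant on $B_r(z)$. The Poincar\'e inequality gives
\[
\|\Pi_zf\|_\nabla^2\leq\|\chi(f-\bar f)\|_\nabla^2\preceq\int_{B_{2r}(z)}|\nabla f|^2 .
\]
Hence the operator $\int\Pi_z\,\mu(dz)$ has norm $\preceq M$.

On the $n$th Wiener chaos, $n\geq1$, conditional expectation given $\cF_{B_r(z)}$ acts as $\Pi_z^{\otimes n}$; see \cite[Chapter 4]{Jan}. As quadratic forms, $\Pi_z^{\otimes n}\leq\Pi_z\otimes I^{\otimes(n-1)}$. Summing over $n$, we get for every centered $Y\in L^2(\cF_\C)$ that
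\[
\int\big\|\E[Y\,|\,\cF_{B_r(z)}]\big\|_2^2\,\mu(dz)\preceq M\|Y\|_2^2 .
\]
Take $Y=\int Y_z\,\mu(dz)$. Then $\|Y\|_2^2=\int\E\big[Y_z\,\E[Y|\cF_{B_r(z)}]\big]\mu(dz)$, and the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\begin{lemma}\label{lem:lln}
Let $Y=Y(h)\geq0$ be $\cF_{B_3}$-measurable, with $\E[Y^p]<\infty$ for some $p>1$. For each square $V$, almost surely, as $\eps\to0$ through dyadic values,
\[
\eps^2\sum_{z\in\eps\Z^2\cap V}Y(h(z+\eps\,\cdot))\to\cL(V)\,\E[Y].
\]
\end{lemma}
\begin{proof}
If we replace $Y$ by $\min\{Y,\eps^{-1/2}\}$, the left side has variance $\preceq\eps$ by Lemma \ref{lem:bessel}. The error caused by this replacement has mean $\preceq\eps^{(p-1)/2}$. Both bounds are summable over dyadic $\eps$, so the Borel--Cantelli lemma applies.
\end{proof}

\section{Recovering the field from the geodesics}\label{sec:field}
In this section we prove Theorem \ref{thm:meas}. Let $F$ be a bounded Borel function on the space of compact subsets of $\widehat\C$. For $n\geq1$ and a field $g$ on $B_{2^n}$, let $G_n(g)$ be the value of $F$ on the geodesic from $0$ to $1$ if $E_{2^n}(g)$ occurs and this geodesic is unique. Otherwise let $G_n(g)=0$. We first compute how $G_n$ responds to a slowly varying perturbation.

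\begin{lemma}\label{lem:response}
There is a vector $v=v(F)\in\R^2$ with the following property. Let $R=2^n$, and let $f$ be a smooth function on $B_{2R}$ with $f(0)=0$, $|\nabla f|\leq C/R$ and $|\nabla^2f|\leq C/R^2$. Then
\[
\E[G_n(h+f)]=\E[F(\Gamma)]+v\cdot\nabla f(0)+O(R^{-1-\beta}),
\]
where the implicit constant depends only on $C$, $F$ and $\gamma$.
\end{lemma}
\begin{proof}
Set $G_0=0$ and $\Delta_k=G_k(h)-G_{k-1}(h)$. Then $\Delta_k$ is $\cF_{B_{2^k}}$-measurable, and Lemma \ref{lem:exit} gives
\begin{equation}\label{eq:delta}
F(\Gamma)=\sum_{k\geq1}\Delta_k,\qquad\|\Delta_k\|_2\preceq2^{-k(1+\beta)}.
\end{equation}
Fix $\chi\in C_c^\infty(B_2)$ equal to $1$ on $B_1$. Set $\chi_k=\chi(2^{-k}\cdot)$ and $\ell_x(z)=x\cdot z$. Since $\|\chi_k\ell_x\|_\nabla\preceq2^k|x|$, we can define $v$ by
\begin{equation}\label{eq:v}
v\cdot x=\sum_{k\geq1}\E[\Delta_k\,(h,\chi_k\ell_x)_\nabla].
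\end{equation}
Let $x=\nabla f(0)$ and $k\leq n$. We have $\|\chi_kf\|_\nabla\preceq2^k/R\leq1$, and by Taylor's formula $\|\chi_k(f-\ell_x)\|_\nabla\preceq4^k/R^2$. It follows that
\[
\big\|\mathcal E(\chi_kf)-1-(h,\chi_k\ell_x)_\nabla\big\|_2\preceq4^k/R^2 .
\]
Since $\chi_kf=f$ on $B_{2^k}$, the Cameron--Martin theorem gives
\begin{align*}
\E[G_n(h+f)]-\E[G_n(h)]&=\sum_{k\leq n}\E[\Delta_k(\mathcal E(\chi_kf)-1)]\\
&=\sum_{k\leq n}\E[\Delta_k\,(h,\chi_k\ell_x)_\nabla]+O\Big(R^{-2}\sum_{k\leq n}2^{k(1-\beta)}\Big).
\end{align*}
The error term is $O(R^{-1-\beta})$. By \eqref{eq:delta}, so are the terms $k>n$ of \eqref{eq:v} taken together and the difference $\E[G_n(h)]-\E[F(\Gamma)]$.
\end{proof}

For $a\in\C\setminus\{-1\}$ let $m_a(z)=(1+a)z/(1+az)$. These are the M\"obius maps fixing $0$ and $1$. They satisfy $m_a\circ m_b=m_{a+b+ab}$.

\begin{lemma}\label{lem:mobius}
As $a\to0$,
\begin{equation}\label{eq:mobius}
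\E[F(m_a^{-1}(\Gamma))]=\E[F(\Gamma)]-2Q\,v(F)\cdot\bar a+O(|a|^{1+\beta}).
\end{equation}
In particular, $Qv(F)$ depends only on $F$ and the law of $\Gamma$. Moreover, there is an $F$ with $v(F)\neq0$.
\end{lemma}
\begin{proof}
Choose $R=2^n\asymp1/|a|$ with $4R|a|\leq1$. On $B_{2R}$ the field $g=m_a^{-1}\bullet h$ has, modulo constants, the law of $h+f$, where $f(z)=-2Q\log|1+az|$. This function satisfies the assumptions of Lemma \ref{lem:response}, and $\nabla f(0)=-2Q\bar a$. By (M3) we have $F(m_a^{-1}(\Gamma))=G_n(g)$ a.s.\ on $E_R(g)$. So \eqref{eq:mobius} follows from Lemmas \ref{lem:exit} and \ref{lem:response}.

Suppose that $v(F)=0$ for every $F$. Applying \eqref{eq:mobius} to $F\circ m_b^{-1}$, we see that $a\mapsto\E[F(m_a^{-1}(\Gamma))]$ has derivative zero at every $b\neq-1$. It is therefore constant, so $m_a^{-1}(\Gamma)\eqd\Gamma$ for all $a$. Let $|w|=1/2$ and $a=-1/w$. For small $\delta$ we have $|m_a|\geq1/(8\delta)$ on $B_\delta(w)$. By Lemma \ref{lem:exit},
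\[
\P[\Gamma\cap B_\delta(w)\neq\emptyset]=\P[m_a^{-1}(\Gamma)\cap B_\delta(w)\neq\emptyset]\leq\P[\Gamma\not\subset B_{1/(8\delta)}]\preceq\delta^2 .
\]
The circle $\partial B_{1/2}$ is covered by $O(1/\delta)$ such disks, so $\Gamma$ a.s.\ avoids it. This is impossible, since $\Gamma$ joins $0$ to $1$.
\end{proof}

Fix $F$ with $v=v(F)\neq0$. For $\rho\in C_c^\infty(\C)$, $\omega\in\{1,i\}$ and $\eps\in(0,1/2]$ define
\begin{equation}\label{eq:T}
T_\eps(\rho,\omega)=\frac1\eps\int\rho(z)\Big(F\Big(\frac{\Gamma_{z,z+\eps\omega}-z}{\eps\omega}\Big)-\E[F(\Gamma)]\Big)\,d\cL(z),
\end{equation}
where the integrand is set to zero when the geodesic is not unique.

\begin{proposition}\label{prop:weak}
As $\eps\to0$, $T_\eps(\rho,\omega)$ converges weakly in $L^2(\cF_\C)$ to $(\partial_{\omega v}h,\rho)$.
\end{proposition}
\begin{proof}
The argument of $F$ in \eqref{eq:T} is the geodesic from $0$ to $1$ of the field $h(z+\eps\omega\,\cdot)$. Expand it as in \eqref{eq:delta}. The $k$th term is $\cF_{B_{2^k\eps}(z)}$-measurable. We apply Lemma \ref{lem:bessel} to each centered term, with $\mu$ equal to Lebesgue measure on the support of $\rho$ and $M\asymp4^k\eps^2$. This gives
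\[
\|T_\eps(\rho,\omega)\|_2\preceq\sum_{k\geq1}2^k\|\Delta_k\|_2<\infty,
\]
uniformly in $\eps$.

The variables $\mathcal E(f)$ with $f\in C_c^\infty(\C)$ span a dense subspace of $L^2(\cF_\C)$, so it remains to test against them. Weighting by $\mathcal E(f)$ replaces $h$ by $h+f$. Apply Lemmas \ref{lem:exit} and \ref{lem:response} to the function $f(z+\eps\omega\,\cdot)-f(z)$, with $R\asymp1/\eps$. They show that the expectation of the $F$-term in \eqref{eq:T} changes by $\eps\,\partial_{\omega v}f(z)+O(\eps^{1+\beta})$, uniformly in $z$. Therefore
\[
\E[T_\eps(\rho,\omega)\,\mathcal E(f)]\to\int\rho\,\partial_{\omega v}f\,d\cL=\E[(\partial_{\omega v}h,\rho)\,\mathcal E(f)].\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:meas}]
Let $\mathcal H$ be the completed $\sigma$-algebra generated by the geodesics between rational points. A geodesic between two fixed points is a.s.\ a limit of such geodesics, so $T_\eps(\rho,\omega)\in L^2(\mathcal H)$. A closed subspace is weakly closed, so $(\partial_{\omega v}h,\rho)\in L^2(\mathcal H)$ by Proposition \ref{prop:weak}. Since $v$ and $iv$ span $\R^2$, the distribution $\nabla h$ is $\mathcal H$-measurable. It determines $h$ modulo a constant.
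\end{proof}

\section{Collineations are conformal similarities}\label{sec:rigid}
In this section we prove Theorems \ref{thm:conf} and \ref{thm:main}. We need two almost sure properties of a single field, which will be proved in Section \ref{sec:tech}. For an edge $e$ of the grid $\eps\Z^2$, let $z_e$ be its left or bottom endpoint and $w_e$ its other endpoint. Let $n(\delta,V)$ be the maximal number of pairwise disjoint geodesics which meet $V$ and have diameter at least $\delta$.

\begin{proposition}\label{prop:count}
There are constants $q>2$ and $C_0<\infty$ such that the following hold a.s.
\begin{itemize}
\item[(i)] For each dyadic $\eps$ and each edge $e$ of $\eps\Z^2$, there is a $K_e<\infty$ such that $z_e$ and $w_e$ are joined by a concatenation of at most $K_e$ geodesics contained in $B_{3\eps}(z_e)$. For every bounded set $V$,
\[
\sup_{\eps}\ \eps^2\sum_{e:\,z_e\in V}K_e^q<\infty .
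\]
\item[(ii)] For every compact set $V$, the number $n(\delta,V)$ is finite for each $\delta>0$, and along dyadic values $\limsup_{\delta\to0}\delta^2n(\delta,V)\leq C_0\cL(V)$.
\end{itemize}
\end{proposition}

We call a point $z$ \emph{typical} if the following holds for every $u\in\C\setminus\{0\}$, every sequence $u_k\to u$, and every choice of geodesics $P_k$ from $z$ to $z+2^{-k}u_k$. The empirical distribution of the sets $2^k(P_k-z)$, $1\leq k\leq n$, converges weakly to the law of $u\Gamma$ as $n\to\infty$.

\begin{lemma}\label{lem:ergodic}
Almost surely, $\cL$-almost every point is typical.
\end{lemma}

Call a realization of the field \emph{regular} if it satisfies the first sentence of (M1) and the conclusions of Proposition \ref{prop:count} and Lemma \ref{lem:ergodic}. Theorem \ref{thm:conf} follows from the next statement, in which no coupling appears.

\begin{proposition}\label{prop:conf}
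Let $h$ and $h'$ be regular for the parameters $\gamma$ and $\gamma'$, and let $\phi:U\to U'$ be a homeomorphism between domains which preserves geodesics. Then $\phi$ is conformal or anticonformal. Moreover, the law of $\Gamma$ is the same for $\gamma$ and for $\gamma'$.
\end{proposition}

The next two lemmas are stated in the setting of this proposition.

\begin{lemma}\label{lem:sobolev}
We have $\phi\in W^{1,p}_{\mathrm{loc}}(U)$ for some $p>1$.
\end{lemma}
\begin{proof}
Let $V\subset U$ be a closed disk and let $V_1\subset U$ be a compact neighborhood of $V$. Consider the edges $e$ of $\eps\Z^2$ with $z_e\in V$, where $\eps$ is dyadic and so small that $B_{3\eps}(z_e)\subset V_1$. Among the geodesics of Proposition \ref{prop:count}(i) for $e$, let $P_e$ be one whose image has the largest diameter, and call this diameter $d_e$. By the triangle inequality,
\begin{equation}\label{eq:chain}
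|\phi(w_e)-\phi(z_e)|\leq K_ed_e .
\end{equation}
The edges can be divided into a bounded number of classes so that the disks $B_{3\eps}(z_e)$ within each class are disjoint. Within a class, the sets $\phi(P_e)$ are disjoint $D_{h'}$-geodesics in the compact set $\phi(V_1)$. Proposition \ref{prop:count}(ii) for $h'$ therefore gives
\[
\#\{e:d_e\geq\delta\}\preceq\min\{\eps^{-2},\delta^{-2}\},
\]
uniformly in $\eps$ and $\delta>0$. Integrating against $s\delta^{s-1}d\delta$, we get $\sum_ed_e^s\preceq\eps^{s-2}$ for each $s\in(0,2)$.

Since $q>2$, we can choose $s<2$ such that $1/p:=1/q+1/s<1$. By \eqref{eq:chain} and H\"older's inequality,
\[
\Big(\eps^2\sum_e\Big|\frac{\phi(w_e)-\phi(z_e)}{\eps}\Big|^p\Big)^{1/p}\leq\Big(\eps^2\sum_eK_e^q\Big)^{1/q}\Big(\eps^{2-s}\sum_ed_e^s\Big)^{1/s}\preceq1 .
\]
Cut each square of the grid along a diagonal, and let $\phi_\eps$ be the piecewise linear interpolation of $\phi$. On any disk compactly contained in the interior of $V$, the gradients of $\phi_\eps$ are bounded in $L^p$ and $\phi_\eps\to\phi$ uniformly. This proves the lemma.
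\end{proof}

By the Gehring--Lehto theorem, a planar homeomorphism in $W^{1,1}_{\mathrm{loc}}$ is differentiable almost everywhere \cite[Section 3.3]{AIM}. Let $\Omega$ be the set of points where $\phi$ is differentiable. It is a countable union of measurable sets on which $\phi$ is Lipschitz, so the area formula gives
\begin{equation}\label{eq:area}
\cL(\phi(E))=\int_E|\det\nabla\phi|\,d\cL\qquad\text{for measurable }E\subset\Omega;
\end{equation}
see \cite[3.1.8 and 3.2.5]{Fed}.

\begin{lemma}\label{lem:rank}
The set of $z\in\Omega$ where $\nabla\phi(z)$ has rank one has measure zero.
\end{lemma}
\begin{proof}
Suppose not. Then one partial derivative, say the horizontal one $\partial_1\phi$, is nonzero on a subset of positive measure. So there are $c,r>0$ and a compact set $E$ of rank one points, with $\cL(E)>0$, such that for $z\in E$ and $|w-z|\leq r$,
\[
|\partial_1\phi(z)|\geq c,\qquad|\phi(w)-\phi(z)-\nabla\phi(z)(w-z)|\leq\tfrac c6|w-z| .
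\]
For small dyadic $\eps$, there are at least $\cL(E)\eps^{-2}$ horizontal edges $e$ with $z_e$ within distance $\eps$ of $E$. Each of them satisfies $|\phi(w_e)-\phi(z_e)|\geq c\eps/2$. By Proposition \ref{prop:count}(i), there is a $K_0$ independent of $\eps$ such that $K_e\leq K_0$ for at least half of them. For these edges \eqref{eq:chain} gives $d_e\geq c\eps/(2K_0)$. A fixed fraction of the corresponding geodesics $\phi(P_e)$ are pairwise disjoint, and their distance to $\phi(E)$ tends to zero uniformly with $\eps$.

Hence there is a $c_1>0$ such that $\limsup_{\delta\to0}\delta^2n'(\delta,V)\geq c_1$ for every compact neighborhood $V$ of $\phi(E)$. But $\cL(\phi(E))=0$ by \eqref{eq:area}, so $\cL(V)$ can be arbitrarily small. This contradicts Proposition \ref{prop:count}(ii) for $h'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:conf}]
By \eqref{eq:area}, for almost every $z\in\Omega$ at which $A=\nabla\phi(z)$ is invertible, $z$ is typical for $h$ and $\phi(z)$ is typical for $h'$. Fix such a point $z$ and a $u\neq0$, and let $P_k$ be a geodesic from $z$ to $z+2^{-k}u$. For large $k$ it lies in $U$, and $\phi(P_k)$ is a geodesic from $\phi(z)$ to $\phi(z)+2^{-k}(Au+o(1))$. The map $x\mapsto2^k(\phi(z+2^{-k}x)-\phi(z))$ sends $2^k(P_k-z)$ to $2^k(\phi(P_k)-\phi(z))$, and it converges to $A$ locally uniformly. The empirical distributions of the sets $2^k(P_k-z)$ converge and are therefore tight, so we may pass to the limit and obtain
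\begin{equation}\label{eq:law}
A(u\Gamma)\eqd(Au)\,\Gamma'\qquad\text{for all }u\neq0 .
\end{equation}
Here $\Gamma$ and $\Gamma'$ denote the random geodesics from $0$ to $1$ for the parameters $\gamma$ and $\gamma'$, and $A$ is regarded as fixed.

Choose a unit vector $u$ such that $Au$ and $A(iu)$ are orthogonal, and let $s_1$ and $s_2$ be their lengths. Let $W=\max_{x\in\Gamma}|\operatorname{Im}x|$, and define $W'$ in the same way from $\Gamma'$. Comparing the maximal distances from the line $\R Au$ on the two sides of \eqref{eq:law} gives $s_2W\eqd s_1W'$. With $iu$ in place of $u$ we get $s_1W\eqd s_2W'$. Thus $W\eqd(s_1/s_2)^2W$. If $W$ vanished a.s., every horizontal unit segment with rational endpoints would be a geodesic, contrary to Proposition \ref{prop:count}(ii). Since $W$ is finite, we conclude that $s_1=s_2$, so $A$ is a similarity.

Together with Lemma \ref{lem:rank}, this shows that at almost every point $\nabla\phi$ is zero or a similarity. If $\phi$ preserves orientation, then $\det\nabla\phi\geq0$ on $\Omega$, so $\bar\partial\phi=0$ almost everywhere. By Lemma \ref{lem:sobolev} this holds in the sense of distributions, and $\phi$ is holomorphic by Weyl's lemma. If $\phi$ reverses orientation, the same reasoning applies to $\bar\phi$. In either case $\nabla\phi$ is invertible everywhere, so \eqref{eq:law} holds for some similarity $A$. Since the law of $\Gamma$ is invariant under complex conjugation, this gives $\Gamma\eqd\Gamma'$.
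\end{proof}

We now turn to the setting of Theorem \ref{thm:main}.

\begin{lemma}\label{lem:homeo}
Almost surely, every collineation $\phi:(S,D_h)\to(S',D_{h'})$ is a homeomorphism which preserves geodesics.
\end{lemma}
\begin{proof}
Fix $x\neq z$, and order the points between them by setting $y\leq y'$ if $y$ is between $x$ and $y'$. The function $D_h(x,\cdot)$ maps any chain isometrically into $[0,D_h(x,z)]$. So a geodesic from $x$ to $z$ is a maximal chain. Conversely, a maximal chain is compact, and its image has no gap, since a gap could be filled by a geodesic. The geodesics from $x$ to $z$ are thus exactly the maximal chains, and $\phi$ maps them bijectively to the geodesics from $\phi(x)$ to $\phi(z)$.

Let $x_n\to x$. It suffices to show that $\phi(x_n)\to\phi(x)$ along a subsequence, since the same argument applies to $\phi^{-1}$. Fix $w\neq x$ and geodesics $P_n$ from $w$ to $x_n$. Along a subsequence they converge to a geodesic $P$ from $w$ to $x$. Let $\ell$ be the length of $\phi(P)$, and let $P_n'$ be $\phi(P_n)$, started at $\phi(w)$ and stopped if its length reaches $\ell+1$. Along a further subsequence, $P_n'$ converges to a set $P'$ which is either a geodesic starting at $\phi(w)$ or the single point $\phi(w)$.

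By (M5) and Remark \ref{rmk:transfer}, all but finitely many points of $P'$ lie on $P'_n$ for large $n$. The preimage of such a point lies on $P_n$ for large $n$, hence on $P$. As $\phi(P)$ is closed, $P'\subset\phi(P)$. In particular $P'$ has length at most $\ell$, so $P'_n=\phi(P_n)$ for large $n$. In the same way, all but finitely many points of $P$ lie on $P_n$ for large $n$, which gives $\phi(P)\subset P'$. So $P'=\phi(P)$, and the endpoints $\phi(x_n)$ converge to $\phi(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Remark \ref{rmk:transfer} to both surfaces, with $k$ the identity and $B$ ranging over rational disks. Almost surely all the extended fields are regular. On this event, Lemma \ref{lem:homeo} and Proposition \ref{prop:conf} show that any collineation $\phi$ is a homeomorphism which is conformal or anticonformal outside the finite set $Z\cup\phi^{-1}(Z')$. Finite sets are removable, so $S=S'$ and $\phi\in\operatorname{Aut}(S)$. If the laws of $\Gamma$ and $\Gamma'$ differ, Proposition \ref{prop:conf} shows that a.s.\ there is no collineation. We may therefore assume that these laws agree.

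Then \eqref{eq:T} defines the same function of a family of geodesics for both parameters, and $\sigma:=Qv=Q'v'\neq0$ by Lemma \ref{lem:mobius}. Apply Proposition \ref{prop:weak} to both parameters, and Mazur's lemma in the direct sum of the two $L^2$ spaces. After passing to a subsequence, we get deterministic finite convex combinations of the $T_\eps(\rho,\omega)$, the $n$th one using only $\eps\leq1/n$, which converge a.s.\ for both parameters. For a family of arcs $\cG$, let $\Psi_{\rho,\omega}(\cG)$ be the limit of these combinations when it exists. For the geodesics of a whole-plane GFF $g$, it a.s.\ equals $(\partial_{\omega\sigma}g,\rho)/Q$ if the parameter is $\gamma$, and $(\partial_{\omega\sigma}g,\rho)/Q'$ if it is $\gamma'$. It depends only on geodesics between arbitrarily close points near the support of $\rho$.

For each rational disk $B$ we fix three objects. The first is a countable dense subset $\mathcal R_B$ of $C_c^\infty(B)$. The second is a Borel map $\mathfrak d_B$ from fields on $B$ to internal metrics, as in (M2), chosen so that $\mathfrak d_B(g+c)=e^{\xi c}\mathfrak d_B(g)$ for all constants $c$. The third is needed only if $Q\neq Q'$. In that case the laws of $g|_B/Q$ and $g|_B/Q'$ modulo constants are mutually singular, and we fix a Borel set $\mathcal A_B$ which carries the first and is null for the second.

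Let $\cG$ and $\cG'$ be the families of geodesics of the two surfaces. Call $k\in\operatorname{Aut}(S)$ \emph{good} for $h$ if the following hold for every rational disk $B$ with closure in $\C\setminus k(Z)$.
\begin{itemize}
\item[(a)] $\Psi_{\rho,\omega}(k\cG)=(\partial_{\omega\sigma}(k\bullet h),\rho)/Q$ for all $\rho\in\mathcal R_B$ and $\omega\in\{1,i\}$.
\item[(b)] The push-forward of $D_h$ by $k$ has internal metric $\mathfrak d_B((k\bullet h)|_B)$ on $B$.
\item[(c)] If $Q\neq Q'$, then $(k\bullet h)|_B/Q\in\mathcal A_B$.
\end{itemize}
Define goodness for $h'$ in the same way, with the parameter $\gamma'$ and the complement of $\mathcal A_B$. By (M3) and Remark \ref{rmk:transfer}, each fixed $k$ is a.s.\ good. By Fubini's theorem, it is a.s.\ true that Haar-almost every $k$ is good for both fields. We work on this event.

Let $\phi$ be a collineation. Right multiplication by $\phi$ preserves Haar-null sets, so there is a $k'$ which is good for $h'$ and such that $k=k'\circ\phi$ is good for $h$. Then $k\cG=k'\cG'$. By (a), the distribution $(k\bullet h)/Q-(k'\bullet h')/Q'$ has zero gradient outside a finite set, so it is constant there. By (c) we must have $Q=Q'$, that is, $\gamma=\gamma'$. By (b), there is a $c>0$ such that $\phi$ multiplies by $c$ the length of every path which avoids a certain finite set. A geodesic meets this set finitely many times, so by continuity $\phi$ multiplies the length of every geodesic by $c$. Since $\phi$ preserves geodesics, it multiplies all distances by $c$.
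\end{proof}

\section{Proof of Proposition \ref{prop:count} and Lemma \ref{lem:ergodic}}\label{sec:tech}
For each part of Proposition \ref{prop:count} we find a local random variable which bounds the relevant quantity at unit scale, and then apply Lemma \ref{lem:lln}.

\begin{lemma}\label{lem:K}
Let $q=2+\beta$. There is an $\cF_{B_3}$-measurable $K$ with $\E[K^q]<\infty$ such that a.s.\ $0$ and $1$ are joined by a concatenation of at most $K$ geodesics contained in $B_3$.
\end{lemma}
\begin{proof}
Call a dyadic subinterval $[x,x+2^{-j}]$ of $[0,1]$ \emph{bad} if
\[
D_h(x,x+2^{-j};B_2(x))\geq D_h(x,\partial B_2(x)).
\]
This event lies in $\cF_{B_3}$. By scaling and Lemma \ref{lem:exit}, it has probability $\preceq2^{-j(2+2\beta)}$. Let $K$ be one plus the total number of bad intervals. By Minkowski's inequality,
\[
\|K\|_q\preceq1+\sum_{j\geq0}2^j\,2^{-j(2+2\beta)/q}<\infty .
\]
Start from $[0,1]$ and keep bisecting every bad interval. This ends with a partition into at most $K$ intervals, none of which is bad. The endpoints of each are joined by a geodesic in $B_3$.
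\end{proof}

For the next lemma we need near-independence across scales, in the following form \cite[Lemma 3.1]{GM-local}. Let $\mathbb A_r(z)=\{w:r/8<|w-z|<r/2\}$. For every $a>0$ there is a $p_0<1$ such that, if the events $A_k\in\cF_{\mathbb A_{8^{-k}}(z)}$ all have probability at least $p_0$, then
\begin{equation}\label{eq:annuli}
\P[\text{none of }A_1,\dots,A_n\text{ occurs}]\preceq e^{-an}.
\end{equation}

\begin{lemma}\label{lem:N}
There is an $\cF_{B_3}$-measurable $N$ with $\E[N^2]<\infty$ such that $n(1,B_1)\leq N$ a.s.
\end{lemma}
\begin{proof}
Let $\mathbb M_r(z)=\{w:r/4\leq|w-z|\leq3r/8\}$. Let $M(z,r)$ be the maximal number of disjoint arcs in $\mathbb M_r(z)$ which join its two boundary circles and are geodesics for the internal metric of $\mathbb A_r(z)$. This variable is $\cF_{\mathbb A_r(z)}$-measurable, and its law does not depend on $z$ or $r$.

We claim that it is a.s.\ finite. Let $\ell>0$ be smaller than both the $D_h$-distance across $\mathbb M_r(z)$ and the $D_h$-distance from $\mathbb M_r(z)$ to $\partial\mathbb A_r(z)$. Each arc counted by $M(z,r)$ has an initial segment of length $\ell$, and this segment is a geodesic for $D_h$ itself. The set of $D_h$-geodesics of length $\ell$ in $\mathbb M_r(z)$ is compact. By (M5), each element $P$ of this set has a neighborhood in which all elements contain the midpoint of $P$. Finitely many such neighborhoods cover the set, and a disjoint family has at most one member in each. This proves the claim.

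Take $a=20$ in \eqref{eq:annuli}, and choose $M_0$ with $\P[M(z,r)\leq M_0]\geq p_0$. Let $\Lambda_n=8^{-n-1}\Z^2\cap B_2$. Let $\tau$ be the first $n$ such that for every $z\in\Lambda_n$ there is a $k\in\{1,\dots,n\}$ with $M(z,8^{-k})\leq M_0$. Then $\tau$ is $\cF_{B_3}$-measurable, and a union bound gives $\P[\tau>n]\preceq64^ne^{-20n}$. Since $64^3<e^{20}$, the variable $N=M_0\,\#\Lambda_\tau$ has a finite second moment.

A geodesic which meets $B_1$ comes within distance $8^{-\tau-1}$ of some $z\in\Lambda_\tau$. If its diameter is at least $1$, it then crosses $\mathbb M_{8^{-k}}(z)$ for every $k\in\{1,\dots,\tau\}$, and the crossing subarcs are geodesics for the internal metrics. So each $z$ accounts for at most $M_0$ members of a disjoint family, and $n(1,B_1)\leq N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:count}]
For an edge $e$, let $K_e$ be the variable of Lemma \ref{lem:K} for the field $h(z_e+(w_e-z_e)\,\cdot)$. Part (i), with exponent $2+\beta/2$, follows by applying Lemma \ref{lem:lln} to $K^{2+\beta/2}$, once for the horizontal edges and once, after a rotation, for the vertical ones.

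A geodesic which meets $V$ meets $B_\delta(z)$ for some $z\in\delta\Z^2$ within distance $\delta$ of $V$. By Lemma \ref{lem:N}, for dyadic $\delta$,
\[
n(\delta,V)\leq\sum_{z\in\delta\Z^2:\ \operatorname{dist}(z,V)\leq\delta}N(h(z+\delta\,\cdot))<\infty .
\]
Apply Lemma \ref{lem:lln} to $N$, simultaneously for all rational squares. A compact set $V$ has a neighborhood covered by finitely many rational squares whose total area is arbitrarily close to $\cL(V)$. This gives (ii) with $C_0=\E[N]$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:ergodic}]
By translation invariance and Fubini's theorem, it is enough to show that $0$ is a.s.\ typical. The map $h\mapsto h(\cdot/2)$ preserves the law of $h$ modulo constants. It is mixing, since $h$ is Gaussian and $(f,g(2^k\cdot))_\nabla\to0$ for all $f,g\in C_c^\infty(\C)$.

Let $F$ range over a countable family of bounded continuous functions on compact subsets of $\C$ which determines weak convergence and is closed under $F\mapsto-F$. For a closed rational disk $B$ not containing $0$, let $F_B(h)$ be the supremum of $F$ over all geodesics from $0$ to a point of $B$. By Birkhoff's theorem, a.s.\ for all $F$ and $B$,
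\[
\frac1n\sum_{k=1}^nF_B(h(2^{-k}\cdot))\to\E[F_B(h)].
\]
On this event, let $u$, $u_k$ and $P_k$ be as in the definition of a typical point. The set $2^kP_k$ is a geodesic of $h(2^{-k}\cdot)$ from $0$ to $u_k$. Hence, whenever $u$ lies in the interior of $B$,
\[
\limsup_{n\to\infty}\frac1n\sum_{k=1}^nF(2^kP_k)\leq\E[F_B(h)].
\]
The right side is a deterministic function of $B$. For each $u$ it tends to $\E[F(\Gamma_{0,u})]=\E[F(u\Gamma)]$ as $B$ shrinks to $u$, by a.s.\ uniqueness of $\Gamma_{0,u}$ and bounded convergence. The same bound for $-F$ gives the matching lower bound.
\end{proof}

\end{document}
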